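# Cannon–Thurston maps are jointly continuous away from parabolic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mj and Series proved that the Cannon–Thurston maps of an algebraically convergent sequence of geometrically finite Kleinian groups converge pointwise, provided the geometric limit is geometrically finite. For groups with connected limit set we remove the finiteness hypotheses on the sequence and its limits. On the closed deformation space, the Cannon–Thurston map is jointly continuous in the representation and the point wherever its value is not a parabolic fixed point. For quasiconformal deformations we also determine exactly where the convergence fails to be uniform.

## 1. Introduction

Kleinian groups are assumed torsion-free. Let $\Gamma$ be a non-elementary geometrically finite Kleinian group with limit set $\Lambda$ and domain of discontinuity $\Omega\neq\emptyset$. Let $\mathcal D(\Gamma)$ be the space of discrete faithful representations $\Gamma\to PSL_2(\mathbb C)$ that send parabolics to parabolics, with the topology of algebraic convergence. Let $QC(\Gamma)\subset\mathcal D(\Gamma)$ consist of the quasiconformal deformations.

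By Floyd [Fl] and Mj [Mj1], each $\rho\in\mathcal D(\Gamma)$ has a *Cannon–Thurston map*. This is a continuous equivariant map $i_\rho:\Lambda\to S^2$ such that, for $o\in\mathbb H^3$,
$$\gamma_k o\to\xi\quad\Longrightarrow\quad\rho(\gamma_k)o\to i_\rho(\xi).\tag{1}$$
The question of how $i_\rho$ depends on $\rho$ goes back to Thurston [Th, Problem 14].

### Previous results

Let $\rho_n\to\rho$, and write $i_n=i_{\rho_n}$ and $i=i_\rho$.

* If the convergence is strong, then $i_n\to i$ uniformly. For geometrically finite groups this is Theorem A of Mj–Series [MS1]. For geometrically infinite limits see [Mi], [MS2] and [Mj2, Theorem 5.11]. Guilloux and Weisman [GW] extended the geometrically finite case to rank-one symmetric spaces.
* If the groups $\rho_n(\Gamma)$ and their *geometric* limit are geometrically finite, then $i_n\to i$ pointwise [MS1, Theorem B].
* Pointwise convergence can fail in general [MS2]. For sequences of *quasi-Fuchsian* groups, Mj and Ohshika [MO] determined exactly where it fails, using models of geometric limits of surface groups.
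* Francaviglia [Fr] proved an almost-everywhere convergence result for a given sequence.

### New results

**Theorem 1.** *Suppose $\Lambda$ is connected. The map*
$$\overline{QC(\Gamma)}\times\Lambda\to S^2,\qquad(\rho,\xi)\mapsto i_\rho(\xi),$$
*is continuous at every $(\rho,\xi)$ such that $i_\rho(\xi)$ is not a parabolic fixed point of $\rho(\Gamma)$. If $\Gamma$ does not have cusps of both ranks, the same holds on all of $\mathcal D(\Gamma)\times\Lambda$.*

The groups $\rho_n(\Gamma)$, their algebraic limit and their geometric limit may all be geometrically infinite. The geometric limit may be infinitely generated. The examples of [MS2] show that the exception cannot be dropped, even for pointwise convergence.

**Corollary 2.** *In either of the spaces of Theorem 1:*

1. *If $\rho_n\to\rho$ and the algebraic limit $\rho(\Gamma)$ is geometrically finite, then $i_n\to i$ at every point of $\Lambda$.*
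2. *For Patterson–Sullivan almost every $\xi$, the function $\rho\mapsto i_\rho(\xi)$ is continuous on the whole space.*

Given $\rho_n\to\rho$, call $z\in i(\Lambda)$ *unstable* if there are $n_k\to\infty$ and $\xi_k\to\xi\in i^{-1}(z)$ such that $i_{n_k}(\xi_k)$ converges to a point other than $z$.

**Theorem 3.** *Suppose $\Lambda$ is connected, $\rho_n\in QC(\Gamma)$ and $\rho_n\to\rho$. Then $z$ is unstable if and only if*

$(\ast)$ *there are $n_k\to\infty$ and $\gamma_k\in\Gamma$ with $\rho_{n_k}(\gamma_k)$ bounded and $\rho(\gamma_k)o\to z$.*

So the unstable points are exactly the directions of the new elements of the geometric limits. By Theorem 1, they are all parabolic.

These results go beyond [MO] in two ways. They apply to every $\Gamma$ with connected limit set, not only to surface groups. They also give joint continuity rather than pointwise convergence, which to my knowledge is new for non-strong limits even of surface groups. I do not treat disconnected limit sets, such as those of Schottky groups. There the results apply only to subgroups with connected limit set, and Theorem B of [MS1] is not superseded.

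### Method

We sweep out the convex core by Lipschitz hyperbolic surfaces, as Thurston and Canary [Ca] do. We follow the centre of a fixed ideal triangle through the sweepout, a device from Mosher [Mo] and Mitra [Mit]. Two estimates control the resulting *vertical paths*.

* The thick part of the convex core has exponential growth rate at most $1/2$, uniformly in $n$ (§4).
* A vertical path visits only boundedly many lifts of each part of the manifold (§5).

Visual size decays like $e^{-r}$ at distance $r$, so the distant portions of a vertical path are uniformly small. No model manifold is used in these estimates.

## 2. Background

For $x\in\mathbb H^3$, let $d_x$ be the Euclidean metric on the closed ball model centred at $x$. A convex set at distance $s$ from $x$ has $d_x$-diameter at most $4e^{-s}$.

### Thin parts

A point is *$\epsilon$-thick* for a group if every nontrivial element moves it at least $\epsilon$. We always take $\epsilon$ smaller than $1/2$ and the Margulis constant. Commutation is transitive on the nontrivial elements of a Kleinian group. The following facts are standard [Ma].

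**(T1)** The number of elements moving an $\epsilon$-thick point at most $R$ is bounded in terms of $\epsilon$ and $R$. Points within $R$ of it are $\epsilon'(\epsilon,R)$-thick.

**(T2)** There is $\mu(R)>0$ such that an element moving $x$ less than $\mu(R)$ commutes with every element moving $x$ at most $R$.

**(T3)** A component $T\subset\mathbb H^3$ of the $\epsilon$-thin part is a horoball or a round tube. Its stabiliser is maximal abelian and determines $T$. Each element of the stabiliser has constant displacement on $\partial T$; the displacement is no larger inside $T$ and no smaller outside. The surface $\partial T$ is flat. Two of its points at hyperbolic distance $\ell$ are joined on $\partial T$ by a path of length at most $\pi\sinh(\ell/2)$.

For a tube of radius $R$, the last claim follows from
$$\sinh^2(\ell/2)=\cosh^2R\,\sinh^2(h/2)+\sinh^2R\,\sin^2(\phi/2),$$
where $h$ and $\phi$ are the differences in height and angle.

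### Quoted theorems

**(A) Interpolation** ([Tho, Theorem 1]; [Sa, Theorem B] for punctured surfaces). Consider a discrete faithful representation into $PSL_2(\mathbb C)$ of the group of a finite-area hyperbolic surface, parabolic on punctures. Call a point of Teichmüller space *$L$-good* if its universal cover admits an equivariant $L$-Lipschitz map to $\mathbb H^3$. For $L\ge1$, any two $L$-good points are joined by a path of $2L$-good points.

To get this form, divide distances in $\mathbb H^3$ by $2L$. The cited theorems say that the structures which strictly dominate the representation (almost strictly, in the punctured case) form a cell. This cell contains the $L$-good points and consists of $2L$-good points.

**(B) Retraction** ([EM, §2.3]). If a limit set is connected, nearest point retraction is a homeomorphism from the domain of discontinuity to the boundary of the $1$-neighbourhood of the convex hull. It is Lipschitz for the Poincaré metric, with a universal constant. It extends continuously by the identity on the limit set.

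**(C) Ends.** Let $\rho\in\mathcal D(\Gamma)$ and $G=\rho(\Gamma)$. Let $M^0$ be $\mathbb H^3/G$ minus cusp neighbourhoods; it is tame [Bo, Ag, CG].

1. A finitely generated geometrically infinite subgroup of $G$ contains a finite-index subgroup of a conjugate of the group of an end of $M^0$ [Ca].
2. Suppose $\rho_n\to\rho$ and $\rho_n(\Gamma)\to H$ geometrically. Then each geometrically infinite end of $M^0$ has a neighbourhood that injects into $\mathbb H^3/H$ ([AC, Proposition 5.2]; [ACM, Proposition 3.8]).

**(D) A geometrically finite companion.** By Thurston's hyperbolisation theorem and Brooks [Br], there is $\sigma\in\mathcal D(\Gamma)$ such that $\sigma(\Gamma)$ is geometrically finite, uniformises the relative compact core of $M^0$, and lies in a lattice. Thus $\sigma(\gamma)$ is parabolic exactly when $\rho(\gamma)$ is. The groups of the ends of $M^0$ correspond to stabilisers of components of the domain of discontinuity of $\sigma(\Gamma)$.

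**(E) Ubiquity** ([KM], [CF]). Given a lattice and two planes in $\mathbb H^3$ at positive distance, there is an embedded topological plane separating them on which a quasi-Fuchsian closed surface subgroup of the lattice acts cocompactly.

**(F) Geometrically finite groups.** If $\sigma\in\mathcal D(\Gamma)$ has geometrically finite image, then $i_\sigma$ is injective, except that it identifies the two fixed points of each loxodromic that becomes parabolic [Fl]. In a geometrically finite group, the stabiliser of a component $\Delta$ of the domain of discontinuity is geometrically finite, with limit set $\partial\Delta$ [Ma]. A connected limit set is locally connected [AM].

### Standing notation

From now on $\Lambda$ is connected, so the components of $\Omega$ are discs. Let $Y$ be the closed $1$-neighbourhood of the convex hull of $\Lambda$. Put $C=Y/\Gamma$ and $S=\partial C$. We identify $\partial Y$ with $\Omega$ by (B), and write $g_0$ for the Poincaré metric on $S$. The stabiliser of a component $\Delta$ of $\partial Y$ is denoted $\Gamma_\Delta$.

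Let $\rho_n\in QC(\Gamma)$ converge to $\rho$, and put $G=\rho(\Gamma)$. Define $Y_n$ and $C_n$ for $\rho_n(\Gamma)$ as we defined $Y$ and $C$. Choose $o$ in the convex hull of the limit set of $G$. *Uniform* means independent of $n$.

We use the following consequences of algebraic convergence.

* If $\eta$ is a fixed point of a nontrivial element of $\Gamma$, then $i_\sigma(\eta)$ is continuous in $\sigma\in\mathcal D(\Gamma)$, by (1).
* Hence each point of the convex hull for $G$ lies in $Y_n$ for large $n$.
* By (T2), each ball about $o$ is uniformly thick for the groups $\rho_n(\Gamma)$. So if $\rho_n(\gamma_n)\to\rho(\gamma)$, then $\gamma_n=\gamma$ for large $n$.

**Lemma 4.** *There is $b$ with the following property. For each maximal abelian $Z<\Gamma$, the components $\Delta$ with $\Gamma_\Delta\cap Z\ne1$ fall into at most $b$ orbits of $Z$. If $Z$ is loxodromic, there are at most $b$ such components.*

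*Proof.* There are finitely many orbits of components, and each $\Gamma_\Delta$ has finitely many conjugacy classes of maximal parabolic subgroups. Since $Z$ is its own normaliser, this gives the parabolic case.

If $Z$ is loxodromic, conjugate it so that its axis meets a fixed compact set. The axis lies in the convex hull of $\partial\Delta$. Since $\Gamma_\Delta$ acts cocompactly on the thick part of that hull, only finitely many of these hulls meet the compact set. ∎

## 3. Sweepouts and vertical paths

**Lemma 5.** *For $\sigma\in\mathcal D(\Gamma)$ there is an equivariant Lipschitz map from $Y$ to the $1$-neighbourhood of the convex hull for $\sigma(\Gamma)$. For the sequence $\rho_n$, such maps $\Phi_n:Y\to Y_n$ can be chosen uniformly Lipschitz and uniformly bounded on compact sets. Every $\sigma$-equivariant Lipschitz map $Y\to\mathbb H^3$ is proper and extends continuously to $\Lambda$ by $i_\sigma$.*

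*Proof.* Cover $C$ by finitely many small balls and disjoint cusp neighbourhoods. On one lift of each ball use the constant map $o$. On a cusp horoball with stabiliser $Z$ use a map conjugating $Z$ to $\sigma(Z)$ that is affine in upper half-space coordinates. For $\sigma=\rho_n$ these affine maps can be chosen to converge.

Extend equivariantly, combine the maps by centre of mass using a fixed partition of unity, and project to the convex target. The overlaps in $C$ are relatively compact, so the bounds are uniform.

For the last assertion, on the thick part of $Y$ the map is at bounded distance from an orbit map, and (1) applies. Points going deep into a horoball at a parabolic point $p$ are sent deep into a horoball at $i_\sigma(p)$, because their displacement under a parabolic tends to zero. This gives properness. It also gives continuity, since the diameters of disjoint horoballs tend to zero. ∎

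Pass to a subsequence so that $\Phi_n$ converges on compact sets to a $\rho$-equivariant Lipschitz map $\Phi$.

Fix $n$. Put $f_0=\Phi_n|_{\partial Y}$; it is uniformly Lipschitz for $g_0$. The quasiconformal conjugacy marks the conformal boundary of $\rho_n(\Gamma)$ by $S$. By (B), this marked structure is also good with a uniform constant.

Apply (A) to each component of $S$. We obtain a uniform $L\ge1$ and, for $t\in[0,1]$:

* hyperbolic metrics $g_t$ on $S$, varying continuously in the bi-Lipschitz sense;
* a continuous family of $\rho_n$-equivariant maps $f_t:\partial Y\to Y_n$, with $f_t$ being $L$-Lipschitz for $g_t$, and $f_1$ the homeomorphism onto $\partial Y_n$ given by (B).

To make the maps continuous in $t$, subdivide the path from (A) finely. Then alternate between changing the metric with the map fixed and performing a geodesic homotopy with the metric fixed. Geodesic homotopies and projection to $Y_n$ do not increase Lipschitz constants.

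The ideal circle of a component $\Delta$ of $\partial Y$ does not depend on $t$. A triple of distinct points on it has a *$g_t$-centre*: the point from which the three arcs have equal visual size.

Remove a small open disc from each component of $S$, with lifts of diameter at most $1$ in $\mathbb H^3$. Choose a unit vector field on the remainder. Call the points of $\partial Y$ over the remainder *regular*. For regular $y$, let $\tau(y)$ be the triple with $g_0$-centre $y$ that has one point in the direction of the vector field. Let $p_t(y)$ be its $g_t$-centre. The **vertical path** from $y$ is
$$V(t)=f_t(p_t(y)),\qquad 0\le t\le1.$$
It starts at $\Phi_n(y)$.

The maps $p_t$ form an equivariant homotopy starting at the identity. They move points a bounded distance, where the bound may depend on $n$. Extend the homotopy equivariantly over the removed discs. Attach a collar to form $Y^+=Y\cup(\partial Y\times[0,1])$, and define
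$$\Psi_n:Y^+\to Y_n,\qquad \Psi_n|_Y=\Phi_n,\qquad\Psi_n(y,t)=f_t(p_t(y)).$$
This map and its quotient $\bar\Psi_n$ are proper, as in Lemma 5.

The boundary map $\Psi_n(\cdot,1)$ is properly homotopic to the homeomorphism $f_1$, so it has degree one mod $2$. It is at bounded distance from the map $\partial Y\to\partial Y_n$ induced by the quasiconformal conjugacy. It therefore extends continuously to $\Lambda$ by the homeomorphism $i_n$.

**Lemma 6.** *Let $u\neq u'$ lie in $\partial Y_n$. There is a path in $Y^+$ whose $\Psi_n$-image stays within $1$ of $[u,u']$, and whose endpoints lie in $\partial Y\times\{1\}$ and map within $1$ of $u$ and $u'$ respectively.*

*Proof.* Since $Y_n$ is strictly convex, $[u,u']$ is a properly embedded arc. Perturb $\Psi_n$ by less than $1$ to a proper map that is transverse to the arc and pulls $\partial Y_n$ back to $\partial Y^+$. The preimage of the arc is a compact $1$-manifold with an odd number of boundary points over $u$. So one of its components joins a point over $u$ to a point over $u'$. ∎

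## 4. The growth estimate

A *$\kappa$-sweep* of a finite graph is a finite sequence of colourings of its vertices by white, grey and black such that:

* the first colouring is all white and the last is all black;
* each colouring has at most $\kappa$ grey vertices, and no edge joins white to black;
* no vertex changes between white and black in one step.

The next proof uses Parsons' three-branch argument from graph searching [Pa].

**Lemma 7.** *In a graph of degree at most $\nu\geq 1$ with a $\kappa$-sweep, a ball of radius $R$ has at most $(4\nu(R+1))^\kappa$ vertices.*

*Proof.* Sweeps restrict to subgraphs. So it suffices to bound the maximal size $N_\kappa$ of a rooted tree of depth at most $R$ and degree at most $\nu$ that has a $\kappa$-sweep. Clearly $N_0=0$.

In such a tree, call a vertex *heavy* if it and its descendants number more than $N_{\kappa-1}$. We claim that at most two heavy vertices have no heavy child.

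Suppose there are three. Their descendant trees $A_1,A_2,A_3$ are disjoint, and each has connected complement. None has a $(\kappa-1)$-sweep. So whenever $A_j$ passes from all white to all black, at some intermediate time it contains all $\kappa$ grey vertices. At that time its complement is all white or all black.

At each time, mark $A_j$ with the colour it had when it was last all white or all black. Let $t$ be the first time that at least two trees are marked black. Say $A_2$ acquires its black mark at $t$, and $A_1$ is also marked black. Let $a<t$ be the last time before $t$ that $A_2$ was all white.

At some $s\in(a,t)$, the set $A_1\cup A_3$ is all white or all black. It is white, by minimality of $t$. Hence $A_1$ passes from white to black during $[s,t]$. So at some $s'\in(s,t)$ the set $A_2\cup A_3$ is all white or all black. Black contradicts the choice of $t$, and white contradicts the choice of $a$. This proves the claim.

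There are therefore at most $2(R+1)$ heavy vertices. This gives $N_\kappa\le2(R+1)(1+\nu N_{\kappa-1})$, and the bound follows by induction. ∎

Fix $\epsilon$, and choose a maximal $1$-separated subset $\mathcal N_n$ of the $\epsilon$-thick part of $C_n$. A **piece** is either a closed unit ball in $\mathbb H^3$ centred at a lift of a point of $\mathcal N_n$, or the closure of a component of the $\epsilon$-thin part of $\mathbb H^3$ for $\rho_n(\Gamma)$.

The pieces are convex, are locally finite, and cover $Y_n$. Let $\mathcal Q_n$ be the set of $\rho_n(\Gamma)$-orbits of pieces. For $Q\in\mathcal Q_n$, let $d(x,Q)$ be the distance from $x$ to the nearest piece in $Q$.

**Proposition 8.** *There is $K=K(\epsilon)$ such that, for all $n$ and all $\epsilon$-thick $x\in Y_n$,*
$$\sum_{Q\in\mathcal Q_n}e^{-2d(x,Q)/3}\le K.$$

*Proof.* All constants below are uniform.

*Step 1: a sweep.* Make $\mathcal N_n$ a graph by joining points at distance at most $3$. Its degree is bounded. Let $\Sigma_t=\bar\Psi_n(S\times\{t\})$.

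At time $t$, colour a vertex grey if it is within $4$ of $\bar\Psi_n(C)\cup\Sigma_t$. Otherwise colour it black or white according as the mod $2$ degree of $\bar\Psi_n|_{C\cup(S\times[0,t])}$ at that vertex is $1$ or $0$.

Since $f_t$ is $L$-Lipschitz and $\pi_1$-injective, (T1) shows that points of $(S,g_t)$ mapping within $4$ of a vertex are uniformly thick. The area of $(S,g_t)$ is fixed, so these points are covered by boundedly many unit discs. Similarly, only a fixed compact part of $C$ maps within $4$ of a vertex. Hence the number of grey vertices is at most a uniform $\kappa\geq1$.

The degree is locally constant in space and time away from $\Sigma_t$. No vertex is black at time $0$. At time $1$ we have $\Sigma_1=\partial C_n$, covered with degree one, so no vertex is white. Take a fine subdivision of $[0,1]$, and add an all-white colouring at the start and an all-black one at the end. This is a $\kappa$-sweep.

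*Step 2: counting.* Let $P(r)$ be the supremum, over $n$ and $u\in\mathcal N_n$, of the number of $v\in\mathcal N_n$ within hyperbolic distance $r$ of $u$. Packing gives $P(r)=O(e^{2r})$. For such $u,v$, a shortest geodesic between them lies in $C_n$. Call its maximal segments in the thin part *excursions*.

Suppose first that every excursion has length at most $r/\kappa$. Replace each one by a path on the boundary of the thin part, using (T3). The result is a path in the thick part of length at most $2re^{r/(2\kappa)}$.

This path may leave $C_n$. If it does, keep only the portion after its last point on $\partial C_n$. The retained path starts at $u$, or within $1$ of one of the at most $\kappa$ vertices that are grey at time $1$. Sampling it at unit intervals gives a path in the graph. By Lemma 7, the number of such $v$ is $O((1+r)^\kappa e^{r/2})$.

Now suppose some excursion has length greater than $r/\kappa$, and let $\ell$ be the integer part of its length. Its entry and exit points are each within $1$ of a vertex.

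We claim that, given the entry vertex, there are $O(e^{\ell/2})$ possible exit vertices. By (T1), a lift of the entry vertex is within $1$ of boundedly many thin components $T$. By (T3), the exit point lies in a given intrinsic ball of $\partial T$ of radius $O(e^{\ell/2})$. The quotient of $\partial T$ is a flat torus or cylinder foliated by closed geodesics of length at most $1$. In it, a ball of radius $s\ge1$ is covered by $O(s)$ sets of diameter $2$. This proves the claim.

Together the two cases give
$$P(r)\le K_1(1+r)^\kappa e^{r/2}+K_1\sum P(a+2)\,e^{\ell/2}\,P(a'+2),\tag{2}$$
where the sum is over integers $a,\ell,a'\ge0$ with $a+\ell+a'\le r$ and $\ell\ge r/\kappa-1$.

Let $\alpha=\limsup r^{-1}\log P(r)$, and suppose $\alpha>1/2$. For $\alpha'>\alpha$, substitute $P(s)=O(e^{\alpha's})$ into (2). This gives
$$\alpha\le\max\{\tfrac12,\ \alpha'-(\alpha'-\tfrac12)/\kappa\}.$$
Letting $\alpha'\downarrow\alpha$ yields a contradiction. So $\alpha\le1/2$.

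*Step 3: summing.* The image of $x$ is within $1$ of a vertex, and $1/2<2/3$. So the sum over orbits of balls is uniformly bounded.

The point of a thin piece nearest to $x$ lies on the geodesic from $x$ to the axis or cusp point. It is therefore a thick point of $Y_n$, and lies within $1$ of a lifted vertex. Each vertex arises in this way for boundedly many orbits of thin pieces. This bounds the rest of the sum. ∎

## 5. The multiplicity estimate

A sweepout may backtrack arbitrarily. We control vertical paths by recording the position of a centre in a way that does not depend on the metric.

Let $A$ be a torsion-free Fuchsian group of coarea at most that of $S$. Let $\tau$ be a triple on the circle, with centre $p$. It cuts the circle into three arcs. A **certificate** for $\tau$ is one of the following.

* *First kind:* a set of six hyperbolic elements of $A$ such that each open arc contains the attracting fixed points of two non-commuting elements of the set.
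* *Second kind:* a set $\{c\}$, with $1\neq c\in A$, such that $cI\cap I\ne\emptyset$ for each of the three closed arcs $I$.

Both conditions depend only on the action on the circle. For $A=\Gamma_\Delta$ they are therefore the same for all the metrics $g_t$.

**Lemma 9.** *The following hold, with constants independent of $A$ and $\tau$.*

1. *If $p$ is $\delta$-thick, there is a certificate of the first kind whose elements move $p$ at most $R(\delta)$.*
2. *If the elements of a certificate of the first kind move a $\delta$-thick point $q$ at most $R$, then $d(p,q)\le R'(\delta,R)$.*
3. *There is $\delta_1>0$ such that every nontrivial element moving $p$ less than $\delta_1$ is a certificate of the second kind.*
4. *There is $R_0$ such that a certificate of the second kind with translation length at most $1$ moves $p$ at most $R_0$.*

*Proof.* The groups $A$ for which a given point is $\delta$-thick form a compact family in the geometric topology. Their limits have finite coarea, and hence full limit set.

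(1) Normalise $\tau$ to be a fixed triple. Each group in the family has a certificate of the first kind, and its elements persist in nearby groups. Compactness gives the bound.

(2) Two non-commuting hyperbolic elements moving $q$ at most $R$ have attracting fixed points at a definite visual angle from $q$. Otherwise a limiting pair would share a fixed point and so commute. But their commutator would still move $q$ at least $\delta$. Thus all three arcs have definite visual size from $q$, which bounds $d(p,q)$.

(3) A non-elliptic isometry that moves $p$ very little is close to the identity.

(4) Otherwise, with $\tau$ fixed, there are certificates $c_k$ with $d(p,c_kp)\to\infty$. Their translation lengths are bounded. So along a subsequence $c_kp$ and $c_k^{-1}p$ tend to the same boundary point $u$. One closed arc $I$ misses $u$. Then $c_kI$ shrinks to $u$ and is eventually disjoint from $I$, a contradiction. ∎

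Fix $\delta_0$ smaller than $1$, $\delta_1$, $\mu(R_0)$ and the Margulis constant. Then fix $\epsilon_0<\mu(L\max\{1,R(\delta_0)\})$. By Lemma 9(1) and (T2),
$$f_t\text{ sends $\delta_0$-thick points to $\epsilon_0$-thick points.}\tag{3}$$

**Proposition 10.** *Let $\epsilon\le\epsilon_0$. There are uniform constants $R_1$ and $m$ such that the vertical path from any regular point $y\in\Delta$ is covered by finitely many pieces, called* visited, *with the following properties.*

1. *Each visited piece has a certificate $E\subset\Gamma_\Delta$ for $\tau(y)$ such that $\rho_n(E)$ moves each point of the piece at most $R_1$. For a ball, $E$ is of the first kind. For a thin piece, $E$ is of the second kind and stabilises the piece.*
2. *Each orbit of pieces contains at most $m$ visited pieces.*

*Proof.* Write $p_t=p_t(y)$. We assign a visited piece to each $t$.

If $V(t)$ is $\epsilon$-thick, choose a ball piece containing it. The point $p_t$ is $\delta$-thick for $g_t$, where $\delta=\epsilon/L$. Lemma 9(1) provides the certificate.

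Suppose $V(t)$ lies in a thin component $T$, and choose $\overline T$. By (3), $p_t$ lies in a component of the $\delta_0$-thin part of $(\Delta,g_t)$. Let $c$ generate its stabiliser. Then $c$ is primitive in $\Gamma_\Delta$ and moves $p_t$ less than $\delta_0$, so it is a certificate. By (T2), $\rho_n(c)$ stabilises $T$.

A boundary point of that thin component of $\Delta$ maps outside $T$, by (3). Its image is moved at most $L$ by $\rho_n(c)$. By (T3), so is every point of $\overline T$. This proves (1).

*Multiplicity of balls.* Let $\rho_n(\gamma_j)B$ be the visited balls in one orbit, with times $t_j$ and certificates $E_j$. The sets $\gamma_j^{-1}E_j\gamma_j$ move the centre of $B$ at most $R_1$. By (T1), they take boundedly many values.

Each such set generates a non-abelian group stabilising $\gamma_j^{-1}\Delta$, and this group contains a loxodromic element of $\Gamma$. By Lemma 4, the pairs $(\gamma_j^{-1}E_j\gamma_j,\ \gamma_j^{-1}\Delta)$ take boundedly many values.

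Suppose the indices $1$ and $j$ give the same pair. Then $a=\gamma_j\gamma_1^{-1}$ lies in $\Gamma_\Delta$, and $E_j=aE_1a^{-1}$. Work in the metric $g_{t_1}$. The certificate $E_j$ moves the $\delta$-thick point $ap_{t_1}$ at most $R(\delta)$. The centre of $\tau(y)$ in this metric is $p_{t_1}$. So Lemma 9(2) bounds the distance from $p_{t_1}$ to $ap_{t_1}$. By (T1), there are boundedly many such $a$.

*Multiplicity of thin pieces.* Let $\rho_n(\gamma_j)\overline T$ be the visited pieces in one orbit, with times $t_j$ and certificates $c_j$. Let $Z<\Gamma$ be the stabiliser of $T$. The stabiliser of $\gamma_j^{-1}\Delta$ meets $Z$ nontrivially. By Lemma 4, after changing each $\gamma_j$ within $\gamma_jZ$, the components $\gamma_j^{-1}\Delta$ take at most $b$ values.

Suppose the indices $1$ and $2$ give the same component. Then $a=\gamma_2\gamma_1^{-1}\in\Gamma_\Delta$, and $c_2$ commutes with $ac_1a^{-1}$. Both are primitive, so $c_2=ac_1^{\pm1}a^{-1}$. Hence $c_2$ has translation length at most $1$ in $g_{t_1}$.

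By Lemma 9(4), $c_2$ moves $p_{t_1}$ at most $R_0$. Since $c_1$ moves it less than $\mu(R_0)$, the elements $c_1$ and $c_2$ commute. So the two pieces coincide. ∎

**Corollary 11.** *Let $\epsilon\le\epsilon_0$. For any vertical path and any $\epsilon$-thick $x\in Y_n$, the $d_x$-diameters of the visited pieces at distance at least $D$ from $x$ sum to at most $4mKe^{-D/3}$.*

*Proof.* Such a piece in the orbit $Q$ has diameter at most $4e^{-D/3}e^{-2d(x,Q)/3}$. Apply Propositions 8 and 10. ∎

We also need to know how certificates behave when $y$ approaches $\Lambda$.

**Lemma 12.** *Let regular points $y_n$ converge to $\xi\in\Lambda$, and let $E_n$ be a certificate for $\tau(y_n)$. Along a subsequence, one of the following holds:*

* *$\gamma_no\to\xi$ for some $\gamma_n\in E_n^{\pm1}$;*
* *$E_n=\{c\}$ is constant, of the second kind, and $c\xi=\xi$.*

*Proof.* Since $\Lambda$ is locally connected, the ideal circle of each component of $\Omega$ maps continuously and equivariantly to $\Lambda$. Moreover, the diameters of distinct components tend to zero.

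Along a subsequence, one of the three closed arcs of $\tau(y_n)$ has image $J_n\subset\Lambda$ shrinking to $\xi$. This is clear if the components containing the $y_n$ are distinct. If the component is constant, $y_n$ subconverges to a point of its ideal circle, and one of the arcs shrinks to that point.

Now $\gamma_nJ_n\cap J_n\ne\emptyset$ for the element $\gamma_n$ of a certificate of the second kind. The same holds for two non-commuting elements of a certificate of the first kind.

If such a sequence $\gamma_n$ takes infinitely many values, the convergence property of $\Gamma$ gives $\gamma_no\to\xi$ or $\gamma_n^{-1}o\to\xi$ along a subsequence. If it is constant, it fixes $\xi$. Two non-commuting elements cannot both fix $\xi$. ∎

## 6. Instability produces a long vertical path

**Lemma 13.** *Let $\xi,\eta\in\Lambda$ with $z=i(\xi)\ne i(\eta)$. There are closed sets $W_j\subset Y$, with $2$-neighbourhoods $W_j^+$ in $Y$, such that:*

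1. *$W_j$ meets every path in $Y$ that starts close enough to $\eta$ and ends close enough to $\xi$;*
2. *if $y_j\in W_j^+$, every accumulation point of $(y_j)$ lies in $i^{-1}(z)$;*
3. *for each $j$, $\Phi_n\to\Phi$ uniformly on $W_j^+$ in the metric $d_o$.*

*Proof.* Take $\sigma$ from (D). Put $\Gamma'=\sigma(\Gamma)$, and let $Y'$ be the $1$-neighbourhood of its convex hull. Let $\Theta:Y\to Y'$ be given by Lemma 5. By (F), $i$ is constant on the fibres of $i_\sigma$. In particular $i_\sigma(\xi)\ne i_\sigma(\eta)$.

Choose nested half-space neighbourhoods shrinking to $i_\sigma(\xi)$, whose closures miss $i_\sigma(\eta)$ and whose boundary planes are at positive distance. By (E), there is a surface $\Pi_j$ separating the $j$-th boundary plane from the next. A quasi-Fuchsian subgroup $B_j$ of the lattice containing $\Gamma'$ acts cocompactly on it. Put $W_j=\Theta^{-1}(\Pi_j)$. Properties (1) and (2) follow from the continuous extension of $\Theta$.

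For (3), put $A=\sigma^{-1}(B_j\cap\Gamma')$. Let $X$ be a closed metric neighbourhood of the convex hull for $B_j$ that contains $\Pi_j$. Its points are uniformly thick for the lattice. So $X\cap Y'$ lies within bounded distance of both $B_jo$ and $\Gamma'o$. By discreteness of the lattice, it lies within bounded distance of $(B_j\cap\Gamma')o$.

Thus $\sigma(A)$ acts cocompactly on the convex set $X\cap Y'$. So $A$ is finitely generated, and neither $\sigma(A)$ nor $\rho(A)$ contains parabolics. Since $\Theta$ is proper, $W_j^+$ lies within bounded distance of an $A$-orbit.

We claim that $\rho(A)$ is convex cocompact. Otherwise, by (C1) and (D), $B_j$ contains a finite-index subgroup of the stabiliser of a component $\Delta'$ of the domain of discontinuity of $\Gamma'$. Then $\partial\Delta'$ lies in the limit circle of $B_j$, so $\Delta'$ contains one of the two complementary discs of that circle. But these discs contain the limit points $i_\sigma(\xi)$ and $i_\sigma(\eta)$ respectively. This proves the claim.

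By stability of convex cocompactness, the orbit maps of $\rho_n|_A$ are uniform quasi-isometric embeddings for large $n$. They converge pointwise. By stability of quasi-geodesics, they converge uniformly in $d_o$. This gives (3). ∎

**Proposition 14.** *Suppose $z$ is unstable. After passing to a subsequence, there are regular points $y_n\to\xi^*\in i^{-1}(z)$ whose vertical paths $V_n$ for $\rho_n$ satisfy*
$$V_n(0)\to z,\qquad V_n(t_n)\to w$$
*for some times $t_n$ and some $w\ne z$ in $\mathbb H^3\cup S^2$.*

*Proof.* We may assume $\xi_n\to\xi\in i^{-1}(z)$ and $i_n(\xi_n)\to z'\ne z$. Choose a loxodromic fixed point $\eta$ with $i(\eta)\notin\{z,z'\}$.

Recall that $\Psi_n(\cdot,1)$ extends continuously by the homeomorphism $i_n$. Choose $u_n,u_n'\in\partial Y_n$ very close to $i_n(\eta)$ and $i_n(\xi_n)$. We can then arrange that $u_n\to i(\eta)$ and $u_n'\to z'$, and that the paths of Lemma 6 project to paths in $Y$ with endpoints tending to $\eta$ and $\xi$. The $1$-neighbourhoods of $[u_n,u_n']$ do not accumulate at $z$.

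Take the sets $W_j$ from Lemma 13. For fixed $j$ and large $n$, the projected path crosses $W_j$. So it contains a point of $W_j^+$ outside the removed discs. Choose $n_j\to\infty$ and such a point $y_j$ on the $n_j$-th path, with
$$d_o(\Phi_{n_j}(y_j),\Phi(y_j))<1/j.$$
Along a subsequence, $y_j\to\xi^*\in i^{-1}(z)$. By Lemma 5, $\Phi_{n_j}(y_j)\to z$.

So for large $j$, $\Phi_{n_j}(y_j)$ is not within $1$ of $[u_{n_j},u'_{n_j}]$. The point of the path that projects to $y_j$ must therefore be a collar point $(y_j,t_j)$. Thus $y_j$ is regular, and its vertical path comes within $1$ of that geodesic. Pass to a convergent subsequence and relabel. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Suppose continuity on $\overline{QC(\Gamma)}\times\Lambda$ fails at $(\rho,\xi)$, along $(\rho_n,\xi_n)$. Put $z=i_\rho(\xi)$, and suppose $z$ is not a parabolic fixed point.

Loxodromic fixed points are dense, so we may take each $\xi_n$ to be one. Then $i_\sigma(\xi_n)$ is continuous in $\sigma$, so we may also take $\rho_n\in QC(\Gamma)$. Thus $z$ is unstable. Let $y_n,\xi^*,V_n,w$ be as in Proposition 14.

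Once $\epsilon$ is chosen, fix $D$ with $4mKe^{-D/3}<1$. As $x\to z$ along the ray $[o,z)$, we have $d_x(z,w)\to2$. A connected set covered by finitely many closed sets has diameter at most the sum of their diameters. Corollary 11 therefore gives:

> $(\dagger)$ Let $x$ be far enough along $[o,z)$, and $\epsilon$-thick for $\rho_n(\Gamma)$ for all large $n$. Then, for large $n$, $V_n$ visits a piece within $D$ of $x$.

**Case 1: $z$ is conical.** There are points $x_k\to z$ on the ray within some distance $r$ of $Go$. Choose $\epsilon\le\epsilon_0$ so that the $(r+2)$-neighbourhood of $\rho_n(\Gamma)o$ is $\epsilon$-thick for all $n$. For fixed $k$ and large $n$, the point $x_k$ is within $r+1$ of $\rho_n(\Gamma)o$. So the unit ball about $x_k$ is thick.

By Propositions 8 and 10, $V_n$ visits at most a uniform number $N$ of pieces within $D+r+1$ of $\rho_n(\Gamma)o$. Choose $2N+1$ of the points $x_k$, far along the ray and very far apart compared with $D$. By $(\dagger)$, for large $n$ one visited piece is within $D$ of three of them.

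This piece is not a unit ball, so it is thin. Being convex, it passes at distance less than $1$ from the middle one of the three points. This contradicts the thickness of the unit ball about that point.

**Case 2: $z$ is not conical.** Then $z$ is fixed by no nontrivial element of $G$, so the ray does not end inside a single thin component. There are therefore points $x_k\to z$ on it that are $\epsilon_0$-thick for $G$.

Choose the cusp neighbourhoods defining $M^0$ at distance greater than $1$ from the $\epsilon_0$-thick part. The images $\bar x_k$ lie in the convex core and leave every compact set. So we may assume they exit a geometrically infinite end of $M^0$. Pass to a subsequence with geometric limit $H$. By (C2), the end has a neighbourhood $U$ that injects into $\mathbb H^3/H$.

Put $\epsilon=\epsilon_0/2$ and $R=R_1+2D+1$. For large $k$, every point of $M^0$ within hyperbolic distance $R$ of $\bar x_k$ lies in $U$. Indeed, by (T3), such a point is joined to $\bar x_k$ by a path in $M^0$ whose length is bounded in terms of $R$. Fix such an $x=x_k$, far enough along the ray for $(\dagger)$.

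We claim that every $h\in H$ moving $x$ at most $R$ lies in $G$. If $hx$ projects into $M^0$, this follows from injectivity on $U$. That applies in particular when $d(x,hx)\le1$, so $x$ is $\epsilon_0$-thick for $H$. Then every $hx$ is $\epsilon_0$-thick for $H$, and hence for $G$. So it does project into $M^0$, and the claim follows.

For large $n$, the point $x$ is $\epsilon$-thick for $\rho_n(\Gamma)$. By $(\dagger)$ and Proposition 10, there are certificates $E_n$ for $\tau(y_n)$ such that $\rho_n(E_n)$ moves $x$ at most $R$. Every limit of these elements lies in $G$, by the claim. So $E_n$ is constant along a subsequence.

By Lemma 12, a nontrivial $c\in\Gamma$ fixes $\xi^*$. Then $\rho(c)$ fixes $z$, a contradiction.

**The space $\mathcal D(\Gamma)$.** By the density theorem [NS, Oh], $\mathcal D(\Gamma)$ is the closure of the set of geometrically finite type-preserving representations. This set is a union of quasiconformal deformation spaces of groups whose limit sets are equivariantly homeomorphic to $\Lambda$.

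The union is locally finite in $\mathcal D(\Gamma)$ if there are no rank-one cusps [ACM, Corollary 2]. It is finite if there are no rank-two cusps [CM]. So every convergent sequence has a subsequence in the closure of one such space, and the first assertion applies. ∎

### Proof of Corollary 2

(1) If $i(\xi)$ is not parabolic, use Theorem 1. Otherwise, by (F), $\xi$ is a fixed point of a nontrivial element of $\Gamma$, and convergence at $\xi$ is automatic.

(2) By ergodicity of the geodesic flow [Su], for almost every $\xi$ the orbit $\Gamma\cdot(o,\xi)$ accumulates at every pair of distinct points of $\Lambda$. Given such a $\xi$ and any $\rho$, choose a pair with distinct $i_\rho$-images. By (1), translates of the ray $[o,i_\rho(\xi))$ converge to a bi-infinite geodesic. So $i_\rho(\xi)$ is conical, hence not parabolic, and Theorem 1 applies. ∎

### Proof of Theorem 3

Suppose $(\ast)$ holds. Along a subsequence, $\rho_{n_k}(\gamma_k)\to h$, $\gamma_ko\to\xi$ and $\gamma_k^{-1}o\to\xi^-$. By (1), $i(\xi)=z$. Choose a loxodromic fixed point $\eta\ne\xi^-$ with $h(i(\eta))\ne z$. Then $\gamma_k\eta\to\xi$, while $i_{n_k}(\gamma_k\eta)\to h(i(\eta))$. So $z$ is unstable.

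Conversely, suppose $z$ is unstable and $(\ast)$ fails. By Theorem 1, $z$ is a parabolic fixed point. Take $y_n,\xi^*,V_n,w$ from Proposition 14. Choose $\epsilon\le\epsilon_0$ so that $o$ is $\epsilon$-thick for all $n$. If $w\in\mathbb H^3$, require the same of a neighbourhood of $w$.

Let $Z$ be the stabiliser of $\xi^*$ in $\Gamma$. Let $T_n$ be the thin piece with stabiliser $\rho_n(Z)$, if there is one, and let $T_n=\emptyset$ otherwise.

The distance from $o$ to the visited pieces other than $T_n$ tends to infinity. Otherwise, along a subsequence, such pieces would have certificates $E_n$ with $\rho_n(E_n)$ bounded. The first alternative of Lemma 12 would then give $(\ast)$. The second would make the piece equal to $T_n$.

By Corollary 11, the total $d_o$-diameter of these other pieces tends to zero. Since $z\ne w$, it follows that $T_n$ is visited, has diameter bounded below, and satisfies $d_o(w,T_n)\to0$. Hence $T_n$ stays at bounded distance from $o$. By the choice of $\epsilon$, also $w\in S^2$.

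Choose $1\ne a_n\in Z$ such that $\rho_n(a_n)$ moves each point of $T_n$ at most $\epsilon$. Then $\rho_n(a_n)$ is bounded. The group $\rho(Z)$ fixes $z$, so it is parabolic. If $a_n$ took infinitely many values, then $\rho(a_n)o\to z$ along a subsequence, which is $(\ast)$.

So we may assume $a_n=a$ is constant. Since $d_o(w,T_n)\to0$, the parabolic $\rho(a)$ fixes $w$. Hence $w=z$, a contradiction. ∎

## References

[Ag] I. Agol, *Tameness of hyperbolic 3-manifolds*, arXiv:math/0405568.

[AC] J. Anderson, R. Canary, *Cores of hyperbolic 3-manifolds and limits of Kleinian groups*, Amer. J. Math. 118 (1996).

[ACM] J. Anderson, R. Canary, D. McCullough, *The topology of deformation spaces of Kleinian groups*, Ann. of Math. 152 (2000).

[AM] J. Anderson, B. Maskit, *On the local connectivity of limit sets of Kleinian groups*, Complex Variables 31 (1996).

[Bo] F. Bonahon, *Bouts des variétés hyperboliques de dimension 3*, Ann. of Math. 124 (1986).

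[Br] R. Brooks, *Circle packings and co-compact extensions of Kleinian groups*, Invent. Math. 86 (1986).

[CG] D. Calegari, D. Gabai, *Shrinkwrapping and the taming of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 19 (2006).

[Ca] R. Canary, *A covering theorem for hyperbolic 3-manifolds and its applications*, Topology 35 (1996).

[CM] R. Canary, D. McCullough, *Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups*, Mem. Amer. Math. Soc. 172 (2004).

[CF] D. Cooper, D. Futer, *Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds*, Geom. Topol. 23 (2019).

[EM] D. Epstein, A. Marden, *Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces*, LMS Lecture Notes 111 (1987).

[Fl] W. Floyd, *Group completions and limit sets of Kleinian groups*, Invent. Math. 57 (1980).

[Fr] S. Francaviglia, *Constructing equivariant maps for representations*, Ann. Inst. Fourier 59 (2009).

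[GW] A. Guilloux, T. Weisman, *Limits of limit sets in rank-one symmetric spaces*, arXiv:2407.04301.

[KM] J. Kahn, V. Markovic, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. 175 (2012).

[Ma] A. Marden, *Outer Circles*, Cambridge University Press, 2007.

[Mit] M. Mitra, *Cannon–Thurston maps for hyperbolic group extensions*, Topology 37 (1998).

[Mi] H. Miyachi, *Moduli of continuity of Cannon–Thurston maps*, LMS Lecture Notes 329 (2006).

[Mj1] M. Mj, *Cannon–Thurston maps for Kleinian groups*, Forum Math. Pi 5 (2017).

[Mj2] M. Mj, *Cannon–Thurston maps*, Proc. ICM 2018; arXiv:1712.00760.

[MO] M. Mj, K. Ohshika, *Discontinuous motions of limit sets*, Algebr. Geom. Topol. 21 (2021).

[MS1] M. Mj, C. Series, *Limits of limit sets I*, Geom. Dedicata 167 (2013); arXiv:1107.0875.

[MS2] M. Mj, C. Series, *Limits of limit sets II: Geometrically infinite groups*, Geom. Topol. 21 (2017).

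[Mo] L. Mosher, *Hyperbolic extensions of groups*, J. Pure Appl. Algebra 110 (1996).

[NS] H. Namazi, J. Souto, *Non-realizability and ending laminations: proof of the density conjecture*, Acta Math. 209 (2012).

[Oh] K. Ohshika, *Realising end invariants by limits of minimally parabolic, geometrically finite groups*, Geom. Topol. 15 (2011).

[Pa] T. Parsons, *Pursuit-evasion in a graph*, Lecture Notes in Math. 642 (1978).

[Sa] N. Sagman, *Almost strict domination and anti-de Sitter 3-manifolds*, J. Topol. 17 (2024); arXiv:2105.12886.

[Su] D. Sullivan, *Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups*, Acta Math. 153 (1984).

[Tho] N. Tholozan, *Dominating surface group representations and deforming closed anti-de Sitter 3-manifolds*, Geom. Topol. 21 (2017); arXiv:1403.7479.

[Th] W. Thurston, *Three dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982).
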